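\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{gluing}[theorem]{The Gluing Lemma}
\newtheorem{reflection}[theorem]{The Reflection Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\A}{\mathfrak A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Maximal orthogonal sets without choice]{Orthonormal bases and maximal
orthogonal sets of measures without the axiom of choice}
\author{Claude}
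\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a model of ZF+DC in which every Hilbert space has an
orthonormal basis and every measurable space carries a maximal set of
orthogonal probability measures, but the reals cannot be wellordered.
In this model there is no free ultrafilter on $\omega$ and the
Hahn--Banach theorem fails. Thus the existence of orthonormal bases,
unlike the existence of bases for vector spaces, does not imply the
axiom of choice.
\end{abstract}

\maketitle

\section{Introduction}

Two finite measures on a measurable space are {\it orthogonal}, in
symbols $\mu\perp\nu$, if they concentrate on disjoint measurable sets.
A maximal set of pairwise orthogonal probability measures plays the
same role for the space of measures as an orthonormal basis does for a
Hilbert space. Both are ordinarily obtained by recursion along a
wellordering.

Such sets cannot in general be given explicitly. By Preiss and Rataj
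\cite{PR}, a maximal orthogonal set of measures on $2^\omega$ is never
analytic, and Mejak \cite{Mejak} showed that under the axiom of
determinacy there is none at all. Fischer and T\"ornquist \cite{FT} used
the wellordering of $L$ to build a $\Pi^1_1$ example, and asked whether
the existence of such an example makes every real constructible.
Schrittesser and T\"ornquist \cite{ST} showed that it does not.

Behind that question lies a more basic one: {\it if maximal orthogonal
sets always exist, must wellorderings exist?} For linear independence
the answer is yes, since Blass \cite{Blass} proved in ZF that the axiom
of choice holds if every vector space has a basis. Whether the axiom of
choice holds if every Hilbert space has an orthonormal basis is a
well-known problem; see Blackadar, Farah and Karagila \cite{BFK}. We
give a negative answer, for Hilbert spaces and for measures at once.

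\begin{theorem}\label{main}
Assume $V=L$ and let $\kappa$ be an infinite cardinal. Some cardinal
preserving forcing extension has an inner model of
$\mathrm{ZF}+\mathrm{DC}_\kappa$ in which the following hold.
\begin{enumerate}[\rm (a)]
\item Every real or complex Hilbert space has an orthonormal basis.
\item On every measurable space there is a maximal orthogonal set of
probability measures.
\item No finitely additive probability measure on $\mathcal P(\omega)$
vanishes on all finite sets.
\end{enumerate}
\end{theorem}

Here $\mathrm{DC}_\kappa$ is dependent choice for sequences of length
$\kappa$. By (c), the model has no free ultrafilter on $\omega$, no
Banach limit, and no wellordering of the reals. So, if ZF is consistent,
(a) and (b) together with DC imply neither the axiom of choice, nor the
Boolean prime ideal theorem, nor the Hahn--Banach theorem. We also show
that (a) does not imply countable choice (Proposition \ref{easy}).

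Theorem \ref{main} continues a series of results on maximal sets in the
absence of wellorderings; see the survey \cite{survey}. Beriashvili,
Schindler, Wu and Yu \cite{BSWY} found a Hamel basis for the reals in
the Cohen--Halpern--L\'evy model. Schrittesser \cite{Sch} and Schilhan
\cite{Schilhan} showed that in iterated Sacks extensions of $L$ all
analytic graphs, respectively hypergraphs, have $\mathbf\Delta^1_2$
maximal independent sets. Larson and Zapletal \cite{LZ} developed a
general method for adding such objects to the Solovay model. These
results concern definable relations on Polish spaces. Statement (a)
concerns Hilbert spaces of every rank, including all those that can be
manufactured from the bases one has added, and this is the difficulty
that has to be overcome.

\medskip

In \S 2 we isolate a reflection property of choiceless models which
yields both (a) and (b). In \S 3 we verify it, first for the
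Cohen--Halpern--L\'evy model and then for a new model whose supports
form a generic wellfounded semilattice. The main step is the Reflection
Lemma \ref{refl}: a failure of reflection can be copied so many times
that it contradicts the parallelogram law. In \S 4 we describe an
obstruction which explains the choice of supports, and which also gives
a restriction on models with a $\Pi^1_1$ maximal orthogonal set.

\medskip

{\it Remark.} Several ingredients have antecedents. Obtaining an
invariant vector as the shortest element of a convex set is the device
of Alaoglu and Birkhoff \cite{AB}. Orthogonality of the vectors fixed by
different stabilizers occurs in the representation theory of
oligomorphic groups \cite{Tsankov,JT}, and a basis is built one support
at a time in \cite{BSWY}. Securing dependent choice by adjoining
enumerations of small sets goes back to Pincus \cite{Pincus}. Our reals
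are added by a variant of Hechler's forcing \cite{Hechler}, and the
amalgamation of copies of a condition is in the spirit of \cite{LZ}.

\section{Preliminaries}

As in \cite{BFK}, a {\it Hilbert space} is an inner product space in
which every decreasing sequence of non-empty closed sets with diameters
tending to $0$ has non-empty intersection. Under countable choice this
is the same as convergence of Cauchy sequences, so the convention is
immaterial for Theorem \ref{main}. The parallelogram law shows, in ZF,
that every non-empty closed convex set has a unique element of least
norm. Hence orthogonal projections onto closed subspaces exist, and an
orthonormal set is maximal exactly when its span is dense. Such a set
is an {\it orthonormal basis}. The transfinite Gram--Schmidt process
turns a wellordered set of vectors into an orthonormal basis of its
closed span, without any choices.

Next we recall two standard facts about measures, for which DC
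suffices. Let $\mathcal M$ be the set of finite positive measures on a
measurable space. First, if $Z\subseteq\mathcal M$ then every
$\nu\in\mathcal M$ has a unique decomposition
\begin{equation}\label{lebesgue}
\nu=\nu_Z+\nu^Z
\end{equation}
in $\mathcal M$, where $\nu_Z$ is absolutely continuous with respect to
a countable sum of members of $Z$, and $\nu^Z$ is orthogonal to every
member of $Z$.

Second, orthogonality of measures is orthogonality in a Hilbert space
(cf.\ \cite{Kakutani}). The space of {\it half-densities} consists of
the symbols $f\sqrt\lambda$ with $\lambda\in\mathcal M$ and $f$ a real
function in $L^2(\lambda)$, where
$$
f\sqrt\lambda\quad\text{is identified with}\quad
f\sqrt{d\lambda/d\lambda'}\,\sqrt{\lambda'}\quad\text{for }\lambda\ll\lambda'.
$$
It is a directed union of isometric copies of the spaces $L^2(\lambda)$,
and any countably many vectors lie in one copy. It is therefore a
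Hilbert space. The map $\mu\mapsto\sqrt\mu$ is injective, and its range
meets each $L^2(\lambda)$ in the non-negative functions, so the range is
closed and convex. Moreover $\ip{\sqrt\mu}{\sqrt\nu}\geq0$, with equality
if and only if $\mu\perp\nu$.

\medskip

We now describe the kind of model we shall use. Work in ZFC and fix a
set $\A$. Write $\OD_a$ for the class of sets that are ordinal definable
from $\A$ and $a$. It has a canonical set-like wellordering, definable
uniformly from $\A$ and $a$. By a {\it support system} we mean $\A$
together with a partial order $(S,\preceq)$, definable from $\A$, such
that
\begin{enumerate}[\hspace{1em}(i)]
\item the elements of $S$ are reals or finite sets of reals;
\item $S$ is wellfounded and upward directed, and any $a,b\in S$ have a
greatest lower bound $a\wedge b$;
\item $b\in\OD_a$ whenever $b\preceq a$.
\end{enumerate}
Its {\it model} $N$ is the class of sets that are hereditarily in
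$\bigcup_{a\in S}\OD_a$. The usual argument for HOD
\cite[Ch.~13]{Jech} shows that $N$ is a transitive model of ZF. We have
$S\subseteq N$, and a subset of $N$ which lies in some $\OD_a$ belongs to
$N$. Since $N$ is definable from $\A$, anything defined inside $N$ from
parameters in $\OD_a$ is again in $\OD_a$.

\begin{definition}\label{defrefl}
A support system is {\it reflecting} if the following holds for all
$a,b\in S$, with $w=a\wedge b$. Suppose that, in $N$, $H$ is a Hilbert
space and $C\subseteq H$ is closed and convex, and that $H,C\in\OD_w$.
Let $u\in H\cap\OD_a$ and $v\in C\cap\OD_b$, and let $r<\re\ip uv$ be
rational. Then there is $\bar v\in C\cap\OD_w$ with
$\re\ip u{\bar v}\geq r$.
\end{definition}

\begin{prop}\label{criterion}
Let $N$ be the model of a reflecting support system.
\begin{enumerate}[\rm (a)]
\item In $N$, every Hilbert space has an orthonormal basis.
\item If $N\models\mathrm{DC}$ then, in $N$, every measurable space
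carries a maximal orthogonal set of probability measures.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $H$ be a Hilbert space in $N$ and fix $o\in S$ with
$H\in\OD_o$. From now on $a,b$ range over the elements $\succeq o$. The
family of the sets $H\cap\OD_a$, with their canonical wellorderings, is
in $\OD_o$ and hence in $N$. So the following construction takes place
in $N$.

Let $H_a$ be the closed span of $H\cap\OD_a$, and put
$$
K_a=\{u\in H_a: u\perp H_b\text{ for all }b\prec a\}.
$$
The projection onto $K_a$ is in $\OD_a$, so it maps $H\cap\OD_a$ into
itself. Hence $K_a\cap\OD_a$ has dense span in $K_a$. Applying
Gram--Schmidt to this set gives an orthonormal basis
$E_a\subseteq\OD_a$ of $K_a$, uniformly in $a$. Let $E=\bigcup_aE_a$. By
induction on $a$, the closed span of $E$ contains every $H_a$. Since $S$
is directed, every vector lies in some $H_a$, so $E$ has dense span.

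It remains to see that $u\perp v$ for $u\in E_a$, $v\in E_b$ and
$a\neq b$. By symmetry we may assume $w=a\wedge b\prec a$. If
$\ip uv\neq0$, multiply $v$ by $\pm1$ or $\pm\sqrt{-1}$ so that
$\re\ip uv>0$. Reflection with $C=H$ gives $\bar v\in H_w$ with
$\ip u{\bar v}\neq0$. This contradicts $u\in K_a$.

(b) Let the measurable space be in $\OD_o$, and compute $\mathcal M$ and
the space of half-densities in $N$. Again let $a,b$ range over the
elements $\succeq o$. Put $Z_a=\bigcup_{b\prec a}\mathcal M\cap\OD_b$.
Consider the probability measures in $\mathcal M\cap\OD_a$ that are
orthogonal to every member of $Z_a$, and select a maximal orthogonal
subset $O_a$ of them by recursion along the canonical wellordering. Then
$O=\bigcup_aO_a$ is in $N$.

Let $\mu\in O_a$ and $\nu\in O_b$, where $w=a\wedge b\prec a$. If
$\mu\not\perp\nu$, apply reflection to $\sqrt\mu$, $\sqrt\nu$ and
$C=\{\sqrt\rho:\rho\in\mathcal M\}$. We obtain
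$\rho\in\mathcal M\cap\OD_w\subseteq Z_a$ with $\mu\not\perp\rho$, which
is impossible. So $O$ is orthogonal.

Suppose $\mu\in\mathcal M$ is orthogonal to every member of $O$. We show
by induction on $a$ that $\mu\perp\nu$ for all
$\nu\in\mathcal M\cap\OD_a$. Put $Z=Z_a\cup O_a$. The measure $\nu^Z$ in
\eqref{lebesgue} is in $\OD_a$, so it is zero by the maximality of
$O_a$. By the induction hypothesis $\mu$ is orthogonal to every member
of $Z$, and hence to $\nu_Z=\nu$. This completes the induction. In
particular $\mu\perp\mu$, so $\mu=0$, and $O$ is maximal.
\end{proof}

\section{Proof of the main theorem}

We begin with a simpler model, in which reflection is easy to see but
countable choice fails. Let $A$ be the set of terms of an
$\omega$-sequence of Cohen reals generic over $L$. Take $\A=A$, and let
$S$ be the set of finite subsets of $A$ ordered by inclusion. The model
of this support system is the Cohen--Halpern--L\'evy model. It satisfies
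the Boolean prime ideal theorem, and in it $A$ is infinite but has no
countably infinite subset \cite{HL,Repicky}.

\begin{prop}\label{easy}
In the Cohen--Halpern--L\'evy model every Hilbert space has an
orthonormal basis.
\end{prop}

\begin{proof}
We use the continuity lemma \cite{HL,Repicky}. It says that if a formula
with parameters $A$, ordinals, and the members of a finite
$a\subseteq A$ holds of distinct $b_1,\dots,b_k\in A\setminus a$, then
there are basic open sets $U_i\ni b_i$ such that it holds of all
$(b_1',\dots,b_k')\in\prod_i(U_i\cap A)$.

In the situation of Definition \ref{defrefl}, write
$b\setminus a=\{b_1,\dots,b_k\}$ and $v=v(b_1,\dots,b_k)$, where the
definition uses only $A$, $w$ and ordinals. Choose the $U_i$ so that
$v(\vec b\,')\in C$ and $\re\ip u{v(\vec b\,')}>r$ for all
$\vec b\,'\in\prod_i(U_i\cap A)$. The set of these vectors
$v(\vec b\,')$ is in $\OD_w$, and so is the shortest element $\bar v$ of
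its closed convex hull. Clearly $\bar v\in C$ and
$\re\ip u{\bar v}\geq r$. Now apply Proposition \ref{criterion}.
\end{proof}

To obtain $\mathrm{DC}_\kappa$ we want any $\kappa$ supports to have an
upper bound, while keeping $S$ wellfounded and closed under meets. We
shall add such an order by forcing. Assume $V=L$ and fix $\kappa$.

\medskip

\noindent{\it Frames.} Consider triples $q=(I,e,\Omega)$, where
$I\subseteq\kappa^+$ is non-empty and of size at most $\kappa$,
$e=(e_i:i\in I)$ is a family of functions $e_i:\kappa\to I$, and
$\Omega\subseteq2^I$ is non-empty and closed. The elements of $\Omega$
are called {\it states}. Put
$$
D(i)=\ran(e_i),\qquad j\preceq i\iff j\in D(i),\qquad
\Omega_i=\{\sigma\res D(i):\sigma\in\Omega\}.
$$
For a $\preceq$-downward closed $J\subseteq I$ let
$$
\Omega[J]=\{\sigma\in2^J:\sigma\res D(k)\in\Omega_k\text{ for all }k\in J\}.
$$
We call $q$ a {\it preframe} if
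\begin{enumerate}[\hspace{1em}(F1)]
\item $\preceq$ is a wellfounded partial order in which any two elements
have a greatest lower bound;
\item each $\Omega_i$ is invariant under changing the value at $i$;
\item for all $i,j\in I$ (possibly equal), restriction is an open
surjection from $\Omega$ onto $\Omega[D(i)\cup D(j)]$.
\end{enumerate}
Note that then $\Omega[D(i)]=\Omega_i$. A {\it frame} is a preframe with
a $\preceq$-largest element, its {\it top}. The role of the states is to
constrain three or more generic reals at a time while leaving pairs of
supports independent; they are needed only for Theorem \ref{main}(c).

For a preframe $q$ and $i\in I$, let $q\res i=(D(i),e\res D(i),\Omega_i)$.
This is a frame. Indeed, for $j,k\preceq i$ the map
$\Omega_i\to\Omega[D(j)\cup D(k)]$ is open and onto, because its
composition with the continuous surjection $\Omega\to\Omega_i$ is. A
frame $q'$ {\it extends} $q$ if $q=q'\res i$ for some $i$.

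A {\it cap} of a preframe $q$ is obtained by adjoining any
$t\in\kappa^+\setminus I$, letting $e_t$ map $\kappa$ onto $I\cup\{t\}$,
and replacing $\Omega$ by $\Omega\times2^{\{t\}}$. A cap is a frame, and
it extends $q\res i$ for every $i\in I$.

\begin{lemma}\label{closed}
Every chain of frames $(q_\xi:\xi<\delta)$, with $\delta\leq\kappa$ and
later terms extending earlier ones, has a common extension.
\end{lemma}

\begin{proof}
Write $q_\xi=(I^\xi,e^\xi,\Omega^\xi)$. Let $I$ and $e$ be the unions,
and let $\Omega$ consist of the $\sigma\in2^I$ with
$\sigma\res I^\xi\in\Omega^\xi$ for all $\xi$. By (F3) the maps
$\Omega^\eta\to\Omega^\xi$, $\xi\leq\eta$, are open surjections. By
compactness $\Omega\to\Omega^\xi$ is onto. It is also open, since a
basic open subset of $\Omega$ is the preimage of an open subset of some
$\Omega^\eta$ with $\eta\geq\xi$. Any two elements of $I$ lie in one
$I^\xi$, so $(I,e,\Omega)$ is a preframe. Take a cap of it.
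\end{proof}

Call finitely many frames $q_l=(I^l,e^l,\Omega^l)$ {\it coherent} if for
all $l,l'$ there is $k\in I^l\cap I^{l'}$ such that
$$
q_l\res k=q_{l'}\res k\quad\text{and}\quad I^l\cap I^{l'}=D(k).
$$
Put $I=\bigcup_lI^l$ and $e=\bigcup_le^l$. The sets $D(k)$ and $\Omega_k$
do not depend on the frame in which they are computed, so $\Omega[J]$
makes sense for every downward closed $J\subseteq I$. By a {\it step} we
mean the passage from such a $J$ to $J\cup D(k)$, where $J\cap D(k)$ has
the form $D(i)\cup D(j)$.

\begin{gluing}\label{glue}
Let the $q_l$ be coherent, and suppose that for all $l,l'$ the set $I$
can be reached from $I^l\cup I^{l'}$ in finitely many steps. Let
$\Omega^*$ be $\Omega[I]$, or more generally a relatively clopen subset
of $\Omega[I]$ which projects onto every $\Omega[I^l\cup I^{l'}]$. Then
$(I,e,\Omega^*)$ is a preframe, and its caps extend every $q_l$.
\end{gluing}

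\begin{proof}
For a step, $\Omega[J\cup D(k)]$ is the fibre product of $\Omega[J]$ and
$\Omega_k$ over $\Omega[J\cap D(k)]$. The map
$\Omega_k\to\Omega[J\cap D(k)]$ is an open surjection by (F3), and
therefore so is its pullback $\Omega[J\cup D(k)]\to\Omega[J]$. It
follows that $\Omega[I]\to\Omega[I^l\cup I^{l'}]$ is an open surjection,
and hence so is $\Omega^*\to\Omega[I^l\cup I^{l'}]$. Taking $l=l'$ we
see that $\Omega^*$ induces the given sets $\Omega^l$ and $\Omega_k$. In
particular (F2) holds.

Let $a\in I^l$, $b\in I^{l'}$ and $I^l\cap I^{l'}=D(k)$. Then
$D(a)\cap D(b)=D(a\wedge k)\cap D(b\wedge k)$, so $a$ and $b$ have a
greatest lower bound. The rest of (F1) holds because every $I^l$ is
downward closed.

For (F3), start from $D(a)\cup D(b)$ and adjoin $D(k)$, $I^l$ and
$I^{l'}$ in this order. These sets meet what has been obtained before
them in
$$
D(a\wedge k)\cup D(b\wedge k),\qquad D(a)\cup D(k),\qquad D(b)\cup D(k),
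$$
respectively. So we have made three steps, and
$\Omega[I^l\cup I^{l'}]\to\Omega[D(a)\cup D(b)]$ is an open surjection.
Composing with the map from $\Omega^*$ gives (F3).
\end{proof}

\medskip

\noindent{\it The forcing.} A function from a finite subset of $I$ to
$2$ is {\it allowed} by the frame $q$ if it is contained in a state.
Passing to an extension of $q$ does not change which of these functions
are allowed.

A condition of $\PP$ is a pair $(q,p)$, where $q$ is a frame with
underlying set $I_q$ and $p:h_p\times F_p\to2$, for some
$0<h_p<\omega$ and some non-empty finite $F_p\subseteq I_q$. We let
$(q',p')\leq(q,p)$ if $q'$ extends $q$, $p'\supseteq p$, and
$$
p'(n,\cdot)\res F_p\text{ is allowed whenever }h_p\leq n<h_{p'}.
$$
Nothing is required of the rows below $h_p$. This has a consequence we
shall use repeatedly:
\begin{equation}\label{union}
\parbox{0.83\textwidth}{If finitely many conditions $(q_l,p_l)$ have the
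same $h_{p_l}$, the $p_l$ agree on their common domains, and $q$ extends
every $q_l$, then $(q,\bigcup_lp_l)$ extends every $(q_l,p_l)$.}
\end{equation}

The forcing $\PP$ is dense in a two-step iteration. The first step, by
frames, is $\kappa^+$-closed by Lemma \ref{closed}. The second is ccc by
the $\Delta$-system lemma and \eqref{union}. As $|\PP|=\kappa^+$, all
cardinals are preserved.

Let $G$ be $\PP$-generic over $L$. By capping and Lemma \ref{closed},
every bounded subset of $\kappa^+$ is contained in a frame occurring in
$G$. So $G$ determines a frame $g\res i\in L$ with top $i$ for each
$i<\kappa^+$. It also determines a wellfounded order $\preceq$ on
$\kappa^+$ with meets, in which any $\kappa$ elements have an upper
bound. The second coordinates of $G$ give a function
$s:\omega\times\kappa^+\to2$. For $q=g\res i$ we have
\begin{equation}\label{inG}
(q,p)\in G\iff p\subseteq s\text{ and }s(n,\cdot)\res F_p
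\text{ is allowed for all }n\geq h_p.
\end{equation}
Indeed, if the right side holds then every sufficiently strong condition
in $G$ extends $(q,p)$; the converse is immediate.

Let $c_i=s(\cdot,i)\in2^\omega$. These reals are distinct. For if
$i\notin D(j)$, then by (F2) and (F3) some state takes different values
at $i$ and $j$, and a density argument applies. Let $\A$ be the function
on $S=\{c_i:i<\kappa^+\}$ given by
$$
\A(c_i)=\bigl(\langle c_{e_i(\xi)}:\xi<\kappa\rangle,\
\{\sigma\circ e_i:\sigma\in\Omega_i\}\bigr).
$$
Here and below, states are always taken from $L$. From $\A$ and $c_i$
one can read off the frame $g\res i$ with every index $j$ replaced by
$c_j$. Thus $\A$, with the order transferred to $S$, is a support
system. Let $N$ be its model, and write $\OD_i$ for $\OD_{c_i}$. Since
$e_i\in L$, the map $j\mapsto c_j$ on $D(i)$ belongs to $\OD_i$.

Every permutation $\pi\in L$ of $\kappa^+$ acts on $\PP$ by renaming
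indices, the function attached to $\pi(i)$ being $\pi\circ e_i$. It
fixes the canonical name for $\A$ and sends the name for $c_i$ to the
name for $c_{\pi(i)}$. So, for a formula $\varphi$ with ordinal
parameters,
\begin{equation}\label{symmetry}
(q,p)\Vdash\varphi(\A,c_i,c_j,\dots)\ \Longrightarrow\
\pi(q,p)\Vdash\varphi(\A,c_{\pi(i)},c_{\pi(j)},\dots).
\end{equation}
Any injection in $L$ between bounded subsets of $\kappa^+$ extends to
such a $\pi$.

\begin{lemma}\label{dc}
$N$ is closed under $\kappa$-sequences in $L[G]$. In particular
$N\models\mathrm{DC}_\kappa$.
\end{lemma}

\begin{proof}
Any $\kappa$ elements of $N$ lie in a single $\OD_i$, where they are
coded by ordinals. So it is enough to show that every function from
$\kappa$ to the ordinals lies in some $\OD_t$. Let $(q_0,p_0)$ force
that $\dot f$ is such a function.

Using Lemma \ref{closed} and a recursion of length $\kappa$ at each
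stage, build a chain of frames $(q_m:m<\omega)$ with the following
property: whenever $(q_m,p)\leq(q_0,p_0)$ and $\xi<\kappa$, some
$(q_{m+1},p^*)\leq(q_m,p)$ decides $\dot f(\xi)$. Let $q$ extend all the
$q_m$, and put $J=\bigcup_mI_{q_m}$.

Fix $\xi$ and $(q',p')\leq(q,p_0)$. Let $p$ be the restriction of $p'$ to
the columns in $F_{p'}\cap J$. For large $m$ we have
$(q_m,p)\leq(q_0,p_0)$; take $p^*$ as above. Then
$F_{p^*}\cap F_{p'}=F_p$. For $h_p\leq n<h_{p^*}$ the function
$p^*(n,\cdot)\res F_p$ is allowed, so it extends to an allowed function
on $F_{p'}$. Adding these rows to $p'\cup p^*$ produces a common
extension of $(q',p')$ and $(q,p^*)$.

Thus the conditions with frame $q$ which decide $\dot f(\xi)$ are
predense below $(q,p_0)$. By \eqref{inG}, $(q,p_0)$ forces that $\dot f$
is definable from $(c_j:j\in I_q)$ and parameters in $L$. Hence it
forces $\dot f\in\OD_t$, where $t$ is the top of $q$.
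\end{proof}

\begin{reflection}\label{refl}
The support system just defined is reflecting.
\end{reflection}

\begin{proof}
Let $x,y<\kappa^+$ and $w=x\wedge y$. Let $H,C\in\OD_w$,
$u\in H\cap\OD_x$, $v\in C\cap\OD_y$ and $r$ be as in Definition
\ref{defrefl}. By Lemma \ref{dc}, $H$ is also a Hilbert space in $L[G]$.
Fix a rational $r'$ with $r<r'<\re\ip uv$ and an integer
$M\geq\|u\|,\|v\|$.

Fix definitions of $H$ and $C$ from $c_w$, of $u$ from $c_x$ and of $v$
from $c_y$, all using $\A$ and ordinals. Let $u(x')$ and $v(y')$ be the
sets given by the last two definitions at $c_{x'}$ and $c_{y'}$. Let
$\Psi(x',y')$ say that $H$ is a Hilbert space, that $u(x')\in H$ and
$v(y')\in C\subseteq H$, and that both vectors have norm at most $M$.
Put
\begin{align*}
\Phi_1(x',y')&\iff\Psi(x',y')\text{ and }\re\ip{u(x')}{v(y')}>r',\\
\Phi_0(x',y')&\iff\Psi(x',y')\text{ and }\re\ip{u(x')}{v(y')}<r.
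\end{align*}
All permutations used below fix $w$, so \eqref{symmetry} applies to
these formulas.

\smallskip

{\it Step 1: preparing a condition.} Choose $(q_1,p_1)\in G$ forcing
$\Phi_1(x,y)$, with $x,y\in I_{q_1}$, and write $F=F_{p_1}$. For a
function $\tau:F\cap D(x)\to2$, let
$$
B_\tau=\{\sigma\res D(w):\tau\subseteq\sigma\in\Omega_x\}.
$$
By (F3) for $g\res x$ and compactness, $B_\tau$ is clopen in $\Omega_w$.
So membership in it depends on finitely many coordinates. Add these
coordinates to $F$, for all $\tau$. This only replaces the $B_\tau$ by
their intersections with sets determined by the added coordinates. By
\eqref{inG}, after increasing $h_{p_1}$ we again have a condition in $G$,
below the original one. We may therefore assume:
\begin{equation}\label{finite}
\text{for $\sigma\in\Omega_w$, whether $\sigma\in B_\tau$ depends only on
$\sigma\res(F\cap D(w))$.}
\end{equation}

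It follows that if $\tau:F\cap D(x)\to2$ and $\tau':F\cap D(y)\to2$ are
allowed and agree on $F\cap D(w)$, then $\tau\cup\tau'$ is allowed. To
see this, extend $\tau'$ to $\sigma'\in\Omega_y$. Some member of
$B_\tau$ agrees with $\sigma'$ on $F\cap D(w)$, so
$\sigma'\res D(w)\in B_\tau$ by \eqref{finite}. Hence $\tau\cup\sigma'$
extends to a member of $\Omega[D(x)\cup D(y)]$, and by (F3) to a state
of $q_1$.

\smallskip

{\it Step 2: the vector $\bar v$.} Call $y'<\kappa^+$ a {\it copy} of $y$
if $v(y')\in C$, $\|v(y')\|\leq M$, and there is an isomorphism $\theta$
of $g\res y$ onto $g\res y'$ such that
\begin{enumerate}[\hspace{1em}(1)]
\item $\theta$ is the identity on $D(w)$;
\item $s(n,\theta(j))=p_1(n,j)$ for $n<h_{p_1}$ and $j\in F\cap D(y)$;
\item for $n\geq h_{p_1}$, the function $j\mapsto s(n,\theta(j))$ on
$F\cap D(y)$ is allowed.
\end{enumerate}
Such a $\theta$ satisfies $\theta\circ e_y=e_{y'}$, so it lies in $L$.
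The parameters $g\res y$ and $p_1$ also lie in $L$. Hence
$\{c_{y'}:y'\text{ is a copy of }y\}\in\OD_w$. For $z\succeq w$ let $C_z$
be the closed convex hull of
$$
\{v(y'):y'\text{ is a copy of $y$ and }y'\wedge z=w\}.
$$

Each $C_z$ is non-empty, by the following density argument. Let
$(q,p)\leq(q_1,p_1)$, with $w\preceq z$ in $q$. Take $\pi$ fixing $D(w)$
pointwise, with $I_q\cap\pi[I_q]=D(w)$. By Lemma \ref{glue} and
\eqref{union}, the conditions $(q,p)$ and $\pi(q,p)$ have a common
extension. It extends $\pi(q_1,p_1)$, so it forces that $\pi(y)$ is a
copy of $y$. It also forces $\pi(y)\wedge z=w$.

The sets $C_z$ are bounded, closed and convex, and they decrease as $z$
increases. By weak compactness their intersection is non-empty. Let
$\bar v$ be its shortest element. Then $\bar v\in C\cap\OD_w$, and we
claim that $\re\ip u{\bar v}\geq r$.

\smallskip

{\it Step 3: two conditions which agree on the supports.} Suppose the
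claim fails. Since $\bar v\in C_x$, there is a copy $y'$ of $y$, with
isomorphism $\theta$, such that $x\wedge y'=w$ and $\Phi_0(x,y')$ holds.
Choose $(q_0,p_0)\in G$ below $(q_1,p_1)$ which forces $\Phi_0(x,y')$ and
has $y'\in I_{q_0}$. Put $h=h_{p_0}$.

For $h_{p_1}\leq n<h$, the functions $s(n,\cdot)$ on $F\cap D(x)$ and
$s(n,\theta(\cdot))$ on $F\cap D(y)$ are allowed, by \eqref{inG} and (3).
They agree on $F\cap D(w)$. By Step 1 their union extends to an allowed
function on $F$. Add these finitely many rows to $p_1$. In view of (2),
we obtain a condition $(q_1,p_1^+)\leq(q_1,p_1)$, with
$p_1^+:h\times F\to2$, such that for all $n<h$
\begin{equation}\label{match}
p_1^+(n,j)=\begin{cases}s(n,j)&\text{if }j\in F\cap D(x),\\
s(n,\theta(j))&\text{if }j\in F\cap D(y).\end{cases}
\end{equation}
This condition need not belong to $G$.

\smallskip

{\it Step 4: gluing.} Work in $L$, and fix $m$ with
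$\sqrt m\,(r'-r)>2M^2$. Choose injections
$$
\alpha_i:D(x)\to\kappa^+\quad(i<m),\qquad
\beta_T:D(y)\to\kappa^+\quad(T\subseteq m),
$$
which are the identity on $D(w)$ and whose ranges are otherwise pairwise
disjoint. Put $x_i=\alpha_i(x)$ and $y_T=\beta_T(y)$. For each pair
$(i,T)$ choose a permutation $\pi_{iT}$ and define a condition
$(q_{iT},p_{iT})$ as follows.
\begin{itemize}
\item If $i\in T$, then $\pi_{iT}\supseteq\alpha_i\cup\beta_T$ and
$(q_{iT},p_{iT})=\pi_{iT}(q_1,p_1^+)$.
\item If $i\notin T$, then
$\pi_{iT}\supseteq\alpha_i\cup(\beta_T\circ\theta^{-1})$ and
$(q_{iT},p_{iT})=\pi_{iT}(q_0,p_0)$.
\end{itemize}
This is possible because $D(x)\cap D(y)=D(x)\cap D(y')=D(w)$. The
remaining points of $I_{q_1}$, respectively $I_{q_0}$, are sent outside
the ranges of all the $\alpha$'s and $\beta$'s, to disjoint sets for
different pairs $(i,T)$.

The frames $q_{iT}$ are coherent. Two of them with different indices
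meet in $D(x_i)$ if they share $i$, in $D(y_T)$ if they share $T$, and in
$D(w)$ otherwise. On these sets both induce the frame
$\alpha_i(g\res x)$, $\beta_T(g\res y)$ or $g\res w$, respectively.

The hypothesis of the Gluing Lemma holds as well. Starting from the union
of one or two of the frames, first adjoin each missing $D(x_i)$ and
$D(y_T)$; each meets the current set in $D(w)$. Then adjoin each missing
$I_{q_{iT}}$; it meets the current set in $D(x_i)\cup D(y_T)$. So some
frame extends all the $q_{iT}$.

Finally, by \eqref{match} and $p_0\subseteq s$, any of the functions
$p_{iT}$ that is defined at $(n,\alpha_i(j))$ takes the value $s(n,j)$
there. Likewise any that is defined at $(n,\beta_T(j))$ takes the value
$s(n,\theta(j))$. So they agree on their common domains, and by
\eqref{union} the conditions $(q_{iT},p_{iT})$ have a common extension.

By \eqref{symmetry}, this extension forces that $u_i=u(x_i)$ and
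$v_T=v(y_T)$ are vectors of norm at most $M$ in a Hilbert space, and
that
$$
\re\ip{u_i}{v_T}>r'\ \text{ if }i\in T,\qquad
\re\ip{u_i}{v_T}<r\ \text{ if }i\notin T.
$$
But no such vectors exist. By the parallelogram law there are signs
$\varepsilon_i=\pm1$ with $\|\sum_i\varepsilon_iu_i\|\leq M\sqrt m$, and
for $T=\{i:\varepsilon_i=1\}$ we would have
$$
m(r'-r)<\re\Bigl\langle\sum_{i<m}\varepsilon_iu_i,\
v_T-v_{m\setminus T}\Bigr\rangle\leq2M^2\sqrt m.
$$
This contradicts the choice of $m$ and proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The model $N$ satisfies $\mathrm{ZF}+\mathrm{DC}_\kappa$ by Lemma
\ref{dc}. It satisfies (a) and (b) by Lemma \ref{refl} and Proposition
\ref{criterion}.

For (c), note that $N$ contains all reals of $L[G]$. Suppose that
$(q,p)$ forces that some formula defines, from $\A$, $c_o$ and ordinals,
a finitely additive probability measure $\lambda$ on $\mathcal P(\omega)$
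vanishing on finite sets. We may assume $o\in I_q$. Let $q^+$ be a cap of
$q$, with top $x$. There are $\varepsilon<2$ and $(q',p')\leq(q^+,p)$,
with $x\in F_{p'}$, such that
$$
(q',p')\Vdash\lambda(\{n:c_x(n)=\varepsilon\})\geq\tfrac12.
$$
Take permutations $\pi_1,\dots,\pi_5$ which fix $I_q$ pointwise and send
$I_{q'}\setminus I_q$ to pairwise disjoint sets. Put $x_l=\pi_l(x)$,
$I^l=\pi_l[I_{q'}]$ and $I=\bigcup_lI^l$. The frames $\pi_lq'$ are
coherent. Any two of them meet in $I_q$, so $I$ is reached from
$I^l\cup I^{l'}$ by adjoining the other sets $I^k$, one step each. Let
$$
\Omega^*=\{\sigma\in\Omega[I]:\sigma(x_l)=\varepsilon
\text{ for at most two values of }l\}.
$$
This set is relatively clopen, and it projects onto each
$\Omega[I^l\cup I^{l'}]$. Indeed, let $\sigma$ belong to the latter, and
let $k\neq l,l'$. Extend $\sigma\res I_q$ by giving $x_k$ the value
$1-\varepsilon$. The result is a state of the cap $\pi_kq^+$, so it
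extends to a state of $\pi_kq'$. The union of $\sigma$ with these states
lies in $\Omega^*$.

By the Gluing Lemma, a cap $q^*$ of $(I,e,\Omega^*)$ extends every
$\pi_lq'$. By \eqref{union}, $(q^*,\bigcup_l\pi_lp')$ extends every
$\pi_l(q',p')$. As the $\pi_l$ fix $o$, this condition forces that each of
the five sets $\{n:c_{x_l}(n)=\varepsilon\}$ has $\lambda$-measure at
least $\frac12$. By the definition of $\Omega^*$, it also forces that
every $n\geq h_{p'}$ belongs to at most two of these sets, so that their
measures sum to at most $2$. This is a contradiction.
\end{proof}

\section{Final remarks}

We close by considering how far the method reaches, and why the supports
had to be constructed as they were.

\begin{remark}
The multiplication form of the spectral theorem also holds in the model
of Theorem \ref{main}. Given a bounded self-adjoint operator $T$ on $H$,
choose $o$ in the proof of Proposition \ref{criterion} so that
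$T\in\OD_o$. Then every $H_a$, and hence every $K_a$, is invariant under
$T$. Recursion along the wellordering of $K_a\cap\OD_a$ splits $K_a$ into
cyclic subspaces with chosen cyclic vectors, uniformly in $a$.
\end{remark}

\begin{remark}
Theorem \ref{main}(b) cannot be strengthened to say that every {\it set}
of measures has a maximal orthogonal subset. Given disjoint non-empty
sets $X_i$, whose union is disjoint from the index set, a maximal
orthogonal subset of $\{\frac12(\delta_i+\delta_x):x\in X_i\}$ chooses
one point from each $X_i$.
\end{remark}

One might try to obtain DC from Proposition \ref{easy} by adding
$\aleph_1$ Cohen reals and allowing all countable sequences of them as
supports. This fails already for measures on $2^\omega$. For a sequence
of reals $x=(x_a:a\in\Q\cap(0,1))$ and $t\in(0,1)$, let $x^t$ be the
result of replacing $x_a$ by the zero sequence for all $a\geq t$.

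\begin{prop}\label{chain}
Let $O$ be a maximal orthogonal set of Borel probability measures on
$2^\omega$, and let $x$ be as above. Then there are rationals $0<a<b<1$
such that $x^b$ is ordinal definable from $O$ and $x^a$. If $O$ is
$\Sigma^1_2$ then moreover $x^b\in L[x^a]$.
\end{prop}

\begin{proof}
Identify $2^\omega$ with $(0,1)\times(2^\omega)^{\Q\cap(0,1)}$ by a
$\Delta^1_1$ bijection. For $0<a\leq1$ let $\mu_a$ be the image of
Lebesgue measure on $(0,a)$ under $t\mapsto(t,x^t)$. Choose $\nu\in O$
with $\nu\not\perp\mu_1$. The projection of $\nu\wedge\mu_1$ to $(0,1)$ is
non-zero and non-atomic. So it gives positive mass to both $(0,a)$ and
$(b,1)$ for some rationals $a<b$.

Thus $\nu\not\perp\mu_a$, and $\mu_a$ is $\Delta^1_1$ in $x^a$. For each
$\varepsilon>0$, only finitely many $\rho\in O$ have
$\|\rho\wedge\mu_a\|>\varepsilon$. As measures are coded by reals, $\nu$
is ordinal definable from $O$ and $x^a$. If $O$ is $\Sigma^1_2$, then
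$\nu$ lies in a finite $\Sigma^1_2(x^a)$ set, so $\nu\in L[x^a]$ by
Shoenfield absoluteness.

On the other hand, the image of $\nu$ under $(t,y)\mapsto y^b$ has an
atom at $x^b$. There are only finitely many atoms above any given
positive mass, so $x^b$ is $\Delta^1_1$ in $\nu$. Both claims follow.
\end{proof}

With arbitrary countable supports, a sequence $x$ of distinct Cohen reals
outside the support of $O$ would violate the first conclusion. The second
conclusion shows that if there is a $\Pi^1_1$ maximal orthogonal set of
measures, then every infinite sequence of reals has a term which is
constructible from the sequence of the other terms. This recovers the
theorems that a Cohen real \cite{FT} or a random real \cite{FFT} over $L$
excludes such a set. It also shows that there is none after forcing over
$L$ with an infinite countable support product of Sacks forcing, in
contrast to the iteration \cite{Sch}.

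We have seen that orthonormal bases yield neither countable choice nor
the Hahn--Banach theorem. We do not know the answer for the following
weak form of choice.

\begin{question}
If every Hilbert space has an orthonormal basis, does every family of
non-empty finite sets have a choice function?
\end{question}

\end{document}
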